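# Two-fluid equations for weakly interacting bosons at nonzero temperature: a derivation with error bounds for tensors of every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** A weakly interacting Bose gas is considered at temperatures comparable with its chemical potential, where the thermal cloud and the quantum fluctuations contribute at the same order. Existing two-fluid models of this regime rest on truncations or formal expansions. We start from the many-particle Schrödinger equation and take a joint limit of high density and long waves. We prove that the first correction to the mean-field density and current obeys the collisionless two-fluid equations, including the pressure of the quantum fluctuations. The result has an error bound and holds over sound-crossing times for smooth flows of arbitrary amplitude. Nonuniform temperature, counterflow and dipolar forces are allowed. The kinetic pressure, the pressure flux and all higher tensors are found, together with the interaction terms in their evolution equations. We also prove that at nonzero temperature this chain of equations cannot be closed at any finite rank.

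## I. Introduction

Below the condensation temperature a Bose gas moves as two fluids, the superfluid and the gas of excitations. Andreev [1] obtained an extended hydrodynamics of these fluids from the Schrödinger equation, generalizing his zero-temperature model [2]. He added equations for the pressure and the pressure flux to the continuity and Euler equations. In that model the pressure equation is free of interaction, and the quantum fluctuations enter through a source in the equation for the pressure flux. The derivation factorizes the two-particle functions and truncates the chain at the third rank. Neither step has an error estimate.

Another description couples the superfluid to a kinetic equation for quasiparticles. It is due to Landau and Khalatnikov [3] and was developed for dilute gases in Refs. [4–6]. The Lee–Huang–Yang energy [7] was included in the collisionless linear response by Giorgini [8]. The back-reaction of quantum fluctuations on the total density and current was studied in Ref. [9]. These derivations are formal.

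Rigorous results cover other regimes. The one-fluid Euler equations have been derived at leading order [10, 11]. For a dense gas in a large volume, the Bogoliubov [12] and Hartree [13] approximations are known on fixed microscopic time intervals. In the usual mean-field limit there are expansions to all orders [14], and bounds uniform in time for a dispersing condensate [15]. At positive temperature, Ref. [16] obtains a Hartree condensate with a freely moving cloud, and Ref. [17] extracts collision terms for a homogeneous gas. We know of no earlier proof of hydrodynamic equations in which the condensate and the cloud act on each other.

Such a proof is given here (Theorem 1). The limiting model is Khalatnikov's. What is new is its derivation with an error bound, the control of tensors of every rank, and the impossibility of truncating them (Theorem 2). We use the coherent-state expansion [14, 18], a linearized energy of the type used by Chiron and Rousset [19], and matrix Wigner functions [20]. The main difficulty is to control the fluctuations for long times and down to the lowest phonon, where the spectrum is gapless and the occupation numbers diverge.

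In Sec. II the many-particle dynamics is expanded about the condensate. In Sec. III the contribution of the fluctuations is calculated. Section IV contains the final equations and both theorems. Limiting regimes are compared with Ref. [1] in Sec. V, and Sec. VI summarizes the results.

## II. Derivation from the microscopic quantum dynamics

### A. Basic definitions and exact balance equations

Spinless bosons on the torus $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ obey $i\varepsilon\partial_t\Psi=\hat H\Psi$, where

$$\hat H=\sum_i\Big[-\frac{\varepsilon^2}{2}\Delta_i+V(x_i,t)\Big]+\frac1N\sum_{i<j}U(x_i-x_j),\qquad U(x)=\sum_{\xi\in\mathbb Z^3}\frac{w(\varepsilon\xi)}{(2\pi)^3}e^{i\xi\cdot x}.\tag{1}$$

The potential $V$ is smooth. We work in Fock space, with a mean particle number of order $N$, and write

$$\eta=\frac1{N\varepsilon^3},\qquad \bar\varepsilon=\varepsilon\ln\frac1\varepsilon,\qquad \int_k=\int\frac{d^3k}{(2\pi)^3}.$$

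In the variables $x/\varepsilon$ and $t/\varepsilon$ this is the high-density scaling of Refs. [12, 21]. The interaction range, healing length and sound speed are of order one, while the box and the time interval are of order $1/\varepsilon$. The number $\eta$ is of the order of the square root of the gas parameter.

We assume that $w(0)>0$ and $w(k)=\omega(k^2,k/|k|)$ for $k\ne0$. Here $\omega\ge0$ is smooth, even in the direction, rapidly decreasing with all derivatives, and $\omega(0,\cdot)>0$. Let $g$ be the Fourier multiplier $\lim_{\varepsilon\to0}w(\varepsilon\xi)$. For a short-range potential it is the usual interaction constant. The dipolar interaction $w=[1+\epsilon_{dd}(3k_3^2/k^2-1)]e^{-k^2}$ with $0\le\epsilon_{dd}<1$ is also covered.

Let $\Gamma(x,y)=N^{-1}\langle\hat\psi^*(y)\hat\psi(x)\rangle$. Put $\hat k=-i\varepsilon\nabla_x$, $\hat k'=i\varepsilon\nabla_y$ and $\bar k=(\hat k+\hat k')/2$. The hydrodynamic fields are the values at $y=x$ of

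$$n=\Gamma,\qquad j=\bar k\,\Gamma,\qquad Q_r=n\,\mathrm{Sym}\big(\hat k\otimes\hat k'\otimes\bar k^{\otimes(r-2)}\big)\ln\Gamma\quad(r\ge2).\tag{2}$$

Since $\mathrm{Sym}\,\hat k\otimes\hat k'=\bar k^{\otimes2}+\frac{\varepsilon^2}4(\nabla_x+\nabla_y)^{\otimes2}$, the tensors $Q_2$ and $Q_3$ are the central moments of the Wigner function with the Bohm terms removed. They are the kinetic pressure and the pressure flux of Ref. [1], taken for the whole gas.

The exact balance equations are $\partial_tn+\nabla\cdot j=0$ and

$$\partial_tj+\nabla\cdot\Big(\frac{j\otimes j}{n}-\frac{\varepsilon^2}4n\,\nabla\otimes\nabla\ln n+Q_2\Big)+n\nabla(V+U*n)=\mathcal F.\tag{3}$$

The correlation force is $\mathcal F(x)=-\int\nabla U(x-y)[n_2(x,y)-n(x)n(y)]\,dy$, where $n_2$ is the two-particle density divided by $N^2$.

We fix a smooth solution on $[0,t_*]$, with $n_0>0$, of the Euler equations

$$\partial_tn_0+\nabla\cdot(n_0v_0)=0,\qquad \partial_tS_0+\tfrac12v_0^2+V+gn_0=0,\qquad v_0=\nabla S_0.\tag{4}$$

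Throughout, $\varepsilon$ is small and constants are independent of $\varepsilon$, $N$ and $t\in[0,t_*]$. We write $\varepsilon^{-*}$ for a bound $C\varepsilon^{-m}$ whose exponent depends only on the number of derivatives involved.

### B. Phase-space calculus

A function $a(t,x,k)$ on $k\neq0$ has *order* $m$ if, for all $\alpha,\beta,M$,

$$|\partial_{t,x}^\alpha\partial_k^\beta a|\le C_{\alpha\beta M}\,|k|^{m-|\beta|}(1+|k|)^{-M}.$$

The class $\mathcal S^m$ consists of the $\varepsilon$-dependent functions obeying these bounds with $|k|^{m-|\beta|}$ replaced by $\rho^{m-|\beta|}$, where $\rho=|k|+\varepsilon$. We regard a function of order $m$ as an element of $\mathcal S^m$ by multiplying it by a smooth cutoff, equal to $0$ for $|k|<\varepsilon/8$ and to $1$ for $|k|>\varepsilon/4$. Additive constants are not cut off. An element of $\mathcal S^m$ supported in $|k|\le\varepsilon$ lies in $\varepsilon^l\mathcal S^{m-l}$ for every $l$. Thus the cutoff and the value $w(0)$ affect only the remainders below.

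The Weyl operator $\mathrm{Op}\,a$ has plane-wave matrix elements $\hat a(\xi-\xi',\varepsilon(\xi+\xi')/2)$, where $\hat a$ is the Fourier coefficient in $x$. The product of two such operators has the symbol

$$a\#b=\sum_{l,l'}e^{i(l+l')\cdot x}\,\hat a(l,k+\tfrac\varepsilon2l')\,\hat b(l',k-\tfrac\varepsilon2l).$$

Taylor's formula and the inequality $[\rho(k+\varepsilon l)/\rho(k)]^{\pm1}\le1+|l|$ give, for $a\in\mathcal S^m$ and $b\in\mathcal S^{m'}$,

$$a\#b=ab+\frac{\varepsilon}{2i}\{a,b\}+\varepsilon^2\mathcal S^{m+m'-2},\qquad \{a,b\}=\nabla_ka\cdot\nabla_xb-\nabla_xa\cdot\nabla_kb.\tag{5}$$

One factor may also be a homogeneous polynomial in $(k,\varepsilon)$ with smooth coefficients, its degree playing the role of $m$.

Operators with symbols in $\mathcal S^0$ are uniformly bounded, by the Schur test. The trace norm is at most the sum of the moduli of the matrix elements, and the diagonal of the kernel is a Riemann sum in $k$. Hence

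$$\varepsilon^3\|\mathrm{Op}\,a\|_{\rm tr}\le C,\qquad \varepsilon^3(\mathrm{Op}\,a)(x,x)=\int_ka+O(\bar\varepsilon)\qquad(a\in\mathcal S^{-2}).\tag{6}$$

We also use $\rho$ and $\Lambda=(1+k^2)^{1/2}$ as Fourier multipliers, with $k=\varepsilon\xi$. In bounds on matrix elements, a factor $\rho$ on either side raises $m$ by one, and a factor $\Lambda$ leaves it unchanged.

### C. Initial states

Define the local Bogoliubov quantities

$$h_0=k^2/2,\qquad h=h_0+2nw,\qquad E=\sqrt{h_0h},\qquad\lambda=\sqrt{h_0/h}.$$

They are evaluated at $n=n_0$ unless stated otherwise. To a quasiparticle distribution $f(x,k)$ we assign

$$\sigma=\frac{1+f(k)+f(-k)}2,\qquad\tau=\frac{f(k)-f(-k)}2,$$

$$c=\begin{pmatrix}\lambda\sigma&i\tau\\-i\tau&\sigma/\lambda\end{pmatrix},\qquad F=\frac{\lambda+\lambda^{-1}}2\,\sigma+\tau-\frac12.\tag{7}$$

The function $F$ will be the momentum distribution of the noncondensed atoms.

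The initial distribution is $f^{\rm in}=\varphi^2$, with any real $\varphi$ of order $-1/2$. This includes $f^{\rm in}=0$. It also includes the local equilibria

$$f^{\rm in}=\big[e^{(E-k\cdot u(x))/T(x)}-1\big]^{-1}$$

with smooth temperature $T>0$ and smooth subcritical counterflow, $\sup|k\cdot u|/E<1$. The entries $11$, $12$ and $22$ of $c-\frac12$ have orders $0$, $-1$ and $-2$.

Let $\phi=Ae^{iS/\varepsilon}$ solve the mean-field equation

$$i\varepsilon\partial_t\phi=\Big(-\frac{\varepsilon^2}2\Delta+V+U*|\phi|^2\Big)\phi,\qquad\phi|_{t=0}=\sqrt{n_0}\,e^{iS_0/\varepsilon}.\tag{8}$$

Write $\hat\psi=e^{iS/\varepsilon}(\sqrt NA+\hat b)$ and $\hat b=(\hat q+i\hat p)/\sqrt2$. Let $\mathcal C$ be the matrix of symmetrized two-point functions of $(\hat q,\hat p)$. An initial state is called *admissible* if it is a centered Gaussian state of $\hat b$ and

$$\varepsilon^3\|\Lambda^s(\mathcal C-\mathrm{Op}\,c)\Lambda^s\|_{\rm tr}\le C_s\bar\varepsilon\quad\text{at }t=0,\text{ for all }s.\tag{9}$$

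The thermal Bogoliubov state of a uniform gas, with the zero mode of $\hat b$ empty, satisfies (9) with zero error.

Admissible states exist for all the data above. Indeed, a real symmetric $\mathcal C$ with $\mathcal C-\frac12$ of trace class defines a Gaussian state if $\mathcal C+\frac i2J\ge0$, where $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. With $d_\pm=(\lambda^{1/2},\mp i\lambda^{-1/2})^{\mathsf T}/\sqrt2$ we have

$$c+\tfrac i2J=d_+d_+^*+\varphi(k)^2d_+d_+^*+\varphi(-k)^2d_-d_-^*.$$

By (5), $\mathrm{Op}\,c+\frac i2J$ is therefore a nonnegative operator plus a Hermitian remainder. After multiplication on both sides by $\mathrm{diag}(1,\rho)$, the absolute row sums of this remainder are bounded by an even function $\mu(k)\le C_M\varepsilon\rho^{-1}\Lambda^{-M}$, for every $M$. By diagonal dominance, $\mathcal C=\mathrm{Op}\,c+\mathrm{diag}(\mu,\mu\rho^{-2})$ has the required positivity. Summing $\Lambda^{2s}\mu(1+\rho^{-2})$ over the lattice gives (9).

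### D. The condensate and the linearized dynamics

Set $v=\nabla S$ and

$$D=\partial_t+v\cdot\nabla+\tfrac12(\nabla\cdot v),\qquad L=-\frac{\varepsilon^2}2\Big(\Delta-\frac{\Delta A}A\Big),\qquad K=A\,(U*)\,A,\qquad G=L+2K.$$

The exact Heisenberg equation is

$$i\varepsilon D\hat b=L\hat b+K(\hat b+\hat b^*)+N^{-1/2}\hat B+N^{-1}(U*\hat b^*\hat b)\,\hat b,\tag{10}$$

where $\hat B=A\,(U*\hat b^*\hat b)+[U*A(\hat b+\hat b^*)]\,\hat b$. Its linear part is

$$\varepsilon Dq=Lp,\qquad\varepsilon Dp=-Gq.\tag{11}$$

Let $\Theta(t,t')$ be the propagator of (11), and let $\Theta_0$ be the unitary propagator obtained by setting $K=0$. Put $W_s=\Lambda^s\,\mathrm{diag}(\Lambda,\rho)$.

**Lemma 1.** *Let $A$, $1/A$ and $S$ be real and bounded with all derivatives, uniformly in $\varepsilon$. Then for $s=0,1,2,\dots$*

$$\|W_s\Theta W_s^{-1}\|\le C_s,\qquad\|\Theta-\Theta_0\|_{\rm HS}\le C\varepsilon^{-7/2}.\tag{12}$$

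*Proof.* For real solutions consider

$$\mathcal H=\langle p,Lp\rangle+\langle q,Gq\rangle+C_0\varepsilon^2(\|q\|^2+\|p\|^2).$$

For large $C_0$, the form of $L+C_0\varepsilon^2$ is equivalent to $\varepsilon^2\|\cdot\|_{H^1}^2$. Applying $\inf(k^2+w)>0$ to the function $Aq$ then shows that $\mathcal H$ is equivalent to $\|W_0(q,p)\|^2$.

The spatial part of $D$ is antisymmetric, and the terms of order $1/\varepsilon$ cancel in the derivative:

$$\frac{d\mathcal H}{dt}=\langle p,[D,L]p\rangle+\langle q,[D,G]q\rangle-4C_0\varepsilon\langle p,Kq\rangle.$$

Here $[D,L]$ is $\varepsilon^2$ times a second-order differential operator with smooth bounded coefficients, and $[D,K]\in\mathrm{Op}\,\mathcal S^0$ by (5). Thus $|d\mathcal H/dt|\le C\mathcal H$, which proves the case $s=0$.

For $s>0$ apply $(\varepsilon\partial)^\alpha$ with $|\alpha|\le s$ to (11). Its commutator with $D$ is a polynomial of degree $|\alpha|$ in $\varepsilon\partial$. Its commutator with $L/\varepsilon$ is $\varepsilon^2$ times a polynomial of degree $|\alpha|-1$. Its commutator with $K/\varepsilon$ lies in $\mathrm{Op}\,\mathcal S^0$ and acts only on $q$. The resulting sources have $W_0$-norm at most $C\|W_s(q,p)\|$, so Gronwall's inequality applies.

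Finally, $\rho\ge\varepsilon\Lambda$ gives $\|\Theta\Lambda^{-1}\|\le C/\varepsilon$, and $\|\Lambda K\|_{\rm HS}\le C\varepsilon^{-3/2}$. Duhamel's formula with the perturbation $K/\varepsilon$ gives the second bound. ∎

**Lemma 2.** *The solution of (8) has no zeros on $[0,t_*]$. The functions $A^2$ and $S$ have asymptotic expansions in powers of $\varepsilon^2$, valid with all derivatives, with leading terms $n_0$ and $S_0$.*

*Proof.* On smooth functions $U*$ has an expansion in $\varepsilon^2$ with leading term $g$. Insert power series into the Madelung form of (8). Each order obeys the linearization of (4) with a smooth source. This system is hyperbolic, with the positive symmetrizing energy $\int(n_0|\delta v|^2+\delta n\,g\,\delta n)$, so it has smooth solutions on $[0,t_*]$. Borel summation gives a function $\tilde\phi=\tilde Ae^{i\tilde S/\varepsilon}$ with the correct initial value and residual $O(\varepsilon^\infty)$.

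Write $\phi-\tilde\phi=e^{i\tilde S/\varepsilon}(q+ip)$. Then $(q,p)$ solves (11), with coefficients $\tilde A,\tilde S$, up to a source. Let $y=\|W_s(q,p)\|$ with $s\geq2$. While $y\le1$, the $W_s$-norm of the source is at most $O(\varepsilon^\infty)+\varepsilon^{-*}y^2$. Lemma 1 and continuity in time give $y=O(\varepsilon^\infty)$ for every $s$. Time derivatives are controlled by the equation. ∎

### E. Expansion of the many-particle dynamics

From now on $\mathcal C(t)$ denotes the covariance evolved by the linear equations:

$$\mathcal C(t)=\Theta\,\mathcal C(0)\,\Theta^*=\begin{pmatrix}X&Z\\Z^*&Y\end{pmatrix},\qquad\gamma=\tfrac12(X+Y-1)+\tfrac i2(Z^*-Z).$$

The kernel of $\gamma$ is $\langle\hat b^*(y)\hat b(x)\rangle$ in the corresponding Gaussian state. Let $\zeta$ solve $i\varepsilon D\zeta=L\zeta+K(\zeta+\bar\zeta)+\langle\hat B\rangle$ with $\zeta(0)=0$, where the average is taken in that state.

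**Lemma 3.** *For an admissible state and $N\ge\varepsilon^{-96}$, the exact dynamics satisfies*

$$\Gamma=e^{i[S(x)-S(y)]/\varepsilon}\Big[A(x)A(y)+\frac{\zeta(x)A(y)+A(x)\bar\zeta(y)+\gamma(x,y)}N\Big]+O(\varepsilon^{-*}N^{-5/4}),\tag{13}$$

$$n_2-n\otimes n=N^{-1}A(2X-1)A+O(\varepsilon^{-*}N^{-3/2}).\tag{14}$$

*The first relation holds in every $C^r(\mathbb T^6)$ and the second in $L^1(\mathbb T^6)$. Every Sobolev norm of $\zeta$ and $\gamma$ is at most $\varepsilon^{-*}$.*

*Proof. Step 1: the number of excitations.* Represent the state by a vector $\Psi$ through purification, in the frame where $\hat b$ is independent of time. Put $\hat{\mathcal N}=\int\hat b^*\hat b$ and $\|\Psi\|_{(m)}=\|(\hat{\mathcal N}+1)^m\Psi\|$. Equations (6) and (9) and Wick's theorem give $\|\Psi(0)\|_{(m)}\le C_m\varepsilon^{-3m}$.

The generator consists of a quadratic part, with propagator $\mathbb U$, and of cubic and quartic terms $\hat H'$. Since $|U|\le C\varepsilon^{-3}$,

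$$\|\hat H'\Psi\|\le C\varepsilon^{-3}N^{-1/2}\|\Psi\|_{(2)}.$$

The operator $\mathbb U$ acts on the fields by $\Theta$. By (12), $\mathbb U^*\hat{\mathcal N}\mathbb U-\hat{\mathcal N}$ is a quadratic operator whose constant term and Hilbert–Schmidt coefficients are $O(\varepsilon^{-7})$. Therefore $\|\mathbb U\Psi\|_{(m)}\le C_m\varepsilon^{-7m}\|\Psi\|_{(m)}$, and

$$\|\varepsilon^{-1}\mathbb U^*\hat H'\mathbb U\,\Psi\|_{(m)}\le C_m\varepsilon^{-18}N^{-1/2}\|\Psi\|_{(m+2)}$$

for $m=0$. The operator $\mathbb U^*\hat H'\mathbb U$ changes $\hat{\mathcal N}$ by at most four. The bound thus extends to all $m$ with the same power of $\varepsilon$.

It follows that the $l$-th term of the Dyson series for $\Psi(t)$ has $(m)$-norm at most $C_{ml}\varepsilon^{-10m}(\varepsilon^{-24}N^{-1/2})^l$, and $\varepsilon^{-24}N^{-1/2}\le N^{-1/4}$. By unitarity, the remainder $R$ after eight terms obeys $\|R\|\le CN^{-2}$. Conservation of the total particle number gives $\|\Psi(t)\|_{(2)}\le CN^2$, hence $\|R\|_{(2)}\le CN^2$. Thus $\|R\|_{(1)}^2\le\|R\|\,\|R\|_{(2)}\le C$, and

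$$\langle(\hat{\mathcal N}+1)^2\rangle\le C\varepsilon^{-20}.\tag{15}$$

*Step 2: correlation functions.* By (10), the exact two-point functions obey the linear equations for $\mathcal C$ with additional sources. After normal ordering, the Cauchy–Schwarz inequality bounds these sources in $L^2$ by $\varepsilon^{-*}N^{-1/2}\langle(\hat{\mathcal N}+1)^2\rangle$. By (12) and (15), the exact two-point functions differ from $\mathcal C(t)$ by $\varepsilon^{-*}N^{-1/2}$ in Hilbert–Schmidt norm.

Averaging (10) now gives $\|\sqrt N\langle\hat b\rangle-\zeta\|_{L^2}\le\varepsilon^{-*}N^{-1/2}$. Substituting $\hat\psi$ in the definitions yields (14). It also yields (13) with a remainder of size $\varepsilon^{-*}N^{-3/2}$ in $L^2$.

*Step 3: derivatives.* The operator $\mathcal C-\frac12$ obeys the covariance equation with the off-diagonal source $-K/\varepsilon$, whose kernel is smooth. Lemma 1 therefore bounds its Sobolev norms, and then those of $\zeta$, by $\varepsilon^{-*}$.

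In the sector with $M$ particles, $[\partial_{x_1}^\alpha,\hat H]$ has order $|\alpha|-1$ in $x_1$ and coefficients bounded by $\varepsilon^{-*}(1+M/N)$. By induction on $s$, the $H^s$ norm in $x_1$ grows at most by a factor $\varepsilon^{-*}(1+M/N)^s$. Sum over $M$, using (9) and Wick's theorem at $t=0$. This gives $\mathrm{Tr}(1-\Delta)^s\Gamma\le\varepsilon^{-*}$, uniformly in $N$.

The remainder in (13) is thus bounded by $\varepsilon^{-*}$ in every $H^s$. The inequality $\|\cdot\|_{H^s}\le\|\cdot\|_{L^2}^{5/6}\|\cdot\|_{H^{6s}}^{1/6}$ and Sobolev embedding complete the proof. ∎

## III. Contribution of the thermal and quantum fluctuations

### A. Transport of the quasiparticles

Write $\dot a=\partial_ta+\{k\cdot v_0,a\}$, and let $f$ solve

$$\dot f+\{E,f\}=0,\qquad f|_{t=0}=f^{\rm in}.\tag{16}$$

The solution has order $-1$. Indeed, $|dk/dt|\le C|k|$ along rays, so $|k|$ changes by a bounded factor. For bounded $|k|$, the ray equations have bounded derivatives of all orders in the variables $(x,\ln|k|,k/|k|)$. For large $|k|$ use the momentum $k'=k+v_0$. The ray Hamiltonian is then $k'^2/2$ plus a function with bounded derivatives. In both regions the flow has bounded derivatives of all orders with respect to the initial point.

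**Lemma 4.** *Let $c(t)$ be built from the solution of (16). Then for every $s$*

$$\varepsilon^3\|W_s(\mathcal C(t)-\mathrm{Op}\,c(t))W_s\|_{\rm tr}\le C_s\bar\varepsilon.\tag{17}$$

*Proof.* Equations (11) give

$$\varepsilon[D,X]=LZ^*+ZL,\qquad\varepsilon[D,Y]=-GZ-Z^*G,\qquad\varepsilon[D,Z]=LY-XG.\tag{18}$$

By (5) and Lemma 2, $K$ has the symbol $n_0w+\varepsilon^2\mathcal S^{-2}$. For $a\in\mathcal S^m$, the commutator $[D,\mathrm{Op}\,a]$ has the symbol $\dot a+\varepsilon\mathcal S^{m-1}$.

For $X$, $Y$ and $Z$ try the symbols $\lambda\sigma$, $\sigma/\lambda$ and $i\tau+\varepsilon z$, with real $z$. The terms of order one in (18) cancel, because $h_0=E\lambda$ and $h=E/\lambda$. The terms of order $\varepsilon$ require

$$\begin{aligned}(\lambda\sigma)^{\textstyle\cdot}&=-\{h_0,\tau\}+2h_0z,\\(\sigma/\lambda)^{\textstyle\cdot}&=-\{h,\tau\}-2hz,\\ \dot\tau&=-\tfrac12\{h_0,\sigma/\lambda\}-\tfrac12\{h,\lambda\sigma\}.\end{aligned}\tag{19}$$

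The even and odd parts of (16) are $\dot\sigma=-\{E,\tau\}$ and $\dot\tau=-\{E,\sigma\}$. By the Leibniz rule, the latter is the third line of (19). The former reduces each of the first two lines to the same condition,

$$z=\frac{\sigma\dot\lambda}{2E\lambda}+\frac{\{\lambda,\tau\}}{2\lambda}.\tag{20}$$

We take (20) as the definition of $z$. It has order $-2$.

Divide (18) by $\varepsilon$. By (5), the residuals of the equations for $X$, $Z$ and $Y$ lie in $\varepsilon\mathcal S^{-1}$, $\varepsilon\mathcal S^{-2}$ and $\varepsilon\mathcal S^{-3}$, respectively. The constant parts $\frac12$ of $X$ and $Y$ cause no divergence at large $k$, since they contribute exactly $\frac12(L-G)=-K$.

The weights $W_s$ supply one factor $\rho$ to $Z$ and two to $Y$. Every weighted residual is therefore bounded like an element of $\varepsilon\mathcal S^{-1}$. By (6), its trace norm times $\varepsilon^3$ is $O(\varepsilon)$. The same holds for the weighted correction $\varepsilon\,\mathrm{Op}\,z$. Duhamel's formula with (9) and (12) gives (17). ∎

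The weight $\rho$ means that (17) controls only gradients of the phase fluctuation $\hat p$. This is sufficient for the total fields (2), as we now show.

### B. The pressure and the tensors of higher rank

Take the logarithm of (13). The mixed derivative $\hat k\otimes\hat k'$ in (2) annihilates every term that depends on only one of $x,y$. This removes the condensate and the terms linear in $\zeta$. What remains is $N^{-1}\gamma(x,y)/A(x)A(y)$, up to $\varepsilon^{-*}N^{-5/4}$. That error is $O(\eta\bar\varepsilon)$ if $\eta\le\varepsilon^\kappa$ with $\kappa=\kappa(r)$ large enough, which we assume from now on.

Thus $Q_r$ is an average of diagonals of operators $\eta\varepsilon^3B_1\gamma B_2^*$. Each $B_i$ is a nonempty product of the operators $-i\varepsilon A\,\partial_\alpha A^{-1}$, with $r$ factors in total. Hence $B_i\rho^{-1}\Lambda^{-r}$ is uniformly bounded. The $L^1$ norm of a diagonal is at most the trace norm, so (17) allows us to replace $\gamma$ by $\mathrm{Op}\,F$. Equations (5) and (6) then give

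$$\|Q_r-\eta P_r\|_{L^1}\le C\eta\bar\varepsilon,\qquad P_r=\int_kk^{\otimes r}F.\tag{21}$$

### C. Interaction terms in the Euler equation

Let $u$ be a smooth vector field. Equation (14) and the oddness of $\nabla U$ give

$$\int u\cdot\mathcal F=-\eta\varepsilon^3\,\mathrm{Tr}\Big([u^\alpha,\partial_\alpha U*]\,A\big(X-\tfrac12\big)A\Big)+O(\eta\bar\varepsilon).$$

By (5), the commutator has the symbol $-\partial_\beta u^\alpha\,\partial_{k^\beta}(k^\alpha w)+\varepsilon\mathcal S^{-1}$ and is uniformly bounded. Using (17) and (6), and adding (21) for $r=2$, we obtain

$$\mathcal F^\alpha-\partial_\beta Q_2^{\alpha\beta}=-\eta\,\partial_\beta\Sigma^{\alpha\beta}+O(\eta\bar\varepsilon),\tag{22}$$

$$\Sigma^{\alpha\beta}=\int_k\Big[k^\alpha k^\beta F+n_0\big(\lambda\sigma-\tfrac12\big)\partial_{k^\beta}(k^\alpha w)\Big].$$

Equation (22) holds in the sense of distributions, and its error involves a fixed number of derivatives of $u$.

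Now use $\nabla_kE=\frac12(\lambda+\lambda^{-1})k+\lambda n_0\nabla_kw$ and $\partial_nE=\lambda w$, and integrate the part independent of $f$ by parts. The result is

$$\Sigma^{\alpha\beta}=\int_kf\big(k^\alpha\partial_{k^\beta}E+\delta^{\alpha\beta}n_0\partial_nE\big)+\delta^{\alpha\beta}(n_0\mathcal E'-\mathcal E),\qquad\mathcal E(n)=\frac12\int_k(E-h_0-nw).\tag{23}$$

The first term is the stress of the normal fluid. The second is the pressure of the quantum fluctuations.

## IV. Hydrodynamic equations of the two-fluid model

### A. The final equations and their accuracy

The collisionless two-fluid system for a density $\tilde n$, a potential velocity $v_s$ and a distribution $f$ is

$$\begin{aligned}&\partial_t\tilde n+\nabla\cdot(\tilde nv_s+\eta j_n)=0,\qquad j_n=\int_kkf,\\&\partial_tv_s+\nabla\Big[\tfrac12v_s^2+V+g\tilde n+\eta\,\mathcal E'(\tilde n)+\eta\int_kf\,\partial_nE\Big]=0,\\&\partial_tf+\{E+k\cdot v_s,f\}=0,\end{aligned}\tag{24}$$

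where $E$ is evaluated at $\tilde n$. At order zero in $\eta$ it reduces to (4) and (16). Let $n_1$ and $v_1$ be the first-order coefficients of $\tilde n$ and $v_s$. They solve a linear hyperbolic system, which we supply with the initial data $n_1=\int_kF$ and $v_1=0$. Put $j_1=n_1v_0+n_0v_1+j_n$, and let $j_\phi=A^2\nabla S$ be the mean-field current.

**Theorem 1.** *Let $(n_0,S_0)$ be a smooth solution of (4) on $[0,t_*]$ with $n_0>0$, and let the initial state be admissible. For every $r\ge2$ there are $\kappa$, depending only on $r$, and constants $s$, $C$ with the following property. For all small $\varepsilon$, all $\eta\le\varepsilon^\kappa$ and all $t\in[0,t_*]$, the exact evolution under (1) satisfies*

$$\|n-|\phi|^2-\eta n_1\|_{H^{-s}}+\|j-j_\phi-\eta j_1\|_{H^{-s}}+\|Q_r-\eta P_r\|_{L^1}\le C\eta\,\varepsilon\ln\frac1\varepsilon.\tag{25}$$

The mean-field motion, including the Bohm potential, is kept exactly in (25). The error is smaller than the thermal and quantum corrections by the factor $\bar\varepsilon$.

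*Proof.* The bound on $Q_r$ is (21). For the other two, take the first moment of the kinetic equation in (24):

$$\partial_tj_n^\alpha+\partial_\beta\Big(j_n^\alpha v_s^\beta+\int_kf\,k^\alpha\partial_{k^\beta}E\Big)+j_n^\beta\partial_\alpha v_s^\beta+\partial_\alpha\tilde n\int_kf\,\partial_nE=0.$$

Combine it with the first two equations and $\nabla\times v_s=0$. For $\tilde\jmath=\tilde nv_s+\eta j_n$ this gives

$$\partial_t\tilde\jmath+\nabla\cdot(\tilde\jmath\otimes\tilde\jmath/\tilde n+\eta\Sigma)+\tilde n\nabla(V+g\tilde n)=O(\eta^2).$$

Hence $\Xi_1=(n_1,j_1)$ solves $(\partial_t+\mathcal L_0)\Xi_1=(0,-\nabla\cdot\Sigma)$, where $\mathcal L_0$ is the linearized Euler operator in the variables $(n,j)$.

Put $\Xi=\eta^{-1}(n-|\phi|^2,\,j-j_\phi)$. Lemma 3 gives $\|\Xi\|_{C^2}\le C\varepsilon^{-m}$ with a fixed $m$. By (6) and (9), $\Xi(0)=\Xi_1(0)+O(\bar\varepsilon)$ in $L^1$.

The pair $(|\phi|^2,j_\phi)$ satisfies the balance equations with $Q_2=\mathcal F=0$. Subtract them from the exact ones and use (22). The terms nonlinear in $\Xi$ are $O(\eta\varepsilon^{-*})$, so in the sense of distributions

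$$(\partial_t+\mathcal L_\varepsilon)\Xi=(0,-\nabla\cdot\Sigma)+O(\bar\varepsilon).$$

By Lemma 2, the operator $\mathcal L_\varepsilon$ and its adjoint have expansions in $\varepsilon^2$ on smooth functions, with leading terms $\mathcal L_0$ and $\mathcal L_0^*$.

Fix a test function $\vartheta$ at time $t$. Solve the adjoint equation backward as a finite series $\vartheta_\varepsilon=\vartheta_0+\varepsilon^2\vartheta_1+\dots$, with residual $O(\varepsilon^{m+1})$. Each coefficient solves the hyperbolic system adjoint to $\partial_t+\mathcal L_0$ and is smooth. The residual paired with $\Xi$ is $O(\varepsilon)$, so

$$\langle\vartheta,\Xi(t)\rangle=\langle\vartheta_\varepsilon(0),\Xi_1(0)\rangle+\int_0^t\langle\vartheta_\varepsilon,(0,-\nabla\cdot\Sigma)\rangle\,dt'+O(\bar\varepsilon).$$

Replacing $\vartheta_\varepsilon$ by $\vartheta_0$ costs $O(\varepsilon^2)$ and turns the two explicit terms into $\langle\vartheta,\Xi_1(t)\rangle$. Only finitely many derivatives of $\vartheta$ were used, which gives (25). ∎

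### B. Evolution of the pressure, the pressure flux and the higher tensors

By (7), the tensors in Theorem 1 are

$$P_r=\int_kk^{\otimes r}\Big[\frac{h_0+n_0w}E\Big(f+\frac12\Big)-\frac12\Big]\quad(r\text{ even}),\qquad P_r=\int_kk^{\otimes r}f\quad(r\text{ odd}).\tag{26}$$

Add half the sum of the first two lines of (19) to the third. This gives $\dot F+k\cdot\nabla_xF=I$, where

$$I=-\{n_0w,\lambda\sigma+\tau\}-\frac{n_0w}{\lambda}\Big(\frac{\sigma\dot\lambda}{E}+\{\lambda,\tau\}\Big).\tag{27}$$

Taking moments, we obtain for every $r\ge2$

$$\partial_tP_r+\nabla\cdot(v_0P_r)+r\,\mathrm{Sym}(P_r\cdot\nabla v_0)+\nabla\cdot P_{r+1}=\int_kk^{\otimes r}I.\tag{28}$$

The cases $r=2$ and $r=3$ replace the pressure and pressure-flux equations of Ref. [1]. The right-hand side contains all powers of $n_0w$.

### C. Impossibility of truncation

**Theorem 2.** *Let $V=0$, $v_0=0$, and let $n_0$ be constant. Let $f_T=(e^{E/T}-1)^{-1}$ with constant $T>0$. For every $r$ there is an admissible state, with $f^{\rm in}$ arbitrarily close to $f_T$, whose fields $n_1,j_1,P_2,\dots,P_r$ coincide with those of $f_T$ at $t=0$, but whose $n_1$ differs from that of $f_T$ at arbitrarily small positive times. Hence no closed evolution law for these fields holds for all admissible states.*

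*Proof.* Take $f^{\rm in}=f_T+\beta(k)\cos x_1$, with $\beta$ small, smooth, even and compactly supported in $k\ne0$. Section II C provides an admissible state. The initial fields coincide with those of $f_T$ if

$$\int_kk^\alpha(\lambda+\lambda^{-1})\beta=0\quad\text{for all multi-indices }|\alpha|\le r.\tag{29}$$

Put $u=\partial_{k_1}E$ and $a=k_1u+n_0\partial_nE$. The solution of (16) is $f=f_T+\beta\cos(x_1-ut)$. By (23) and the linear equation for $\Xi_1$,

$$(\partial_t^2-n_0g\Delta)\,n_1=\partial_\alpha\partial_\gamma\Sigma^{\alpha\gamma}=-\cos x_1\int_k\beta\,a\cos(ut).$$

The even functions $au^{2l}$, $l=0,1,\dots$, grow like $k_1^{2l+2}$ and are linearly independent. One of them therefore lies outside the span of the finitely many weights in (29). We can thus choose $\beta$ satisfying (29) with $\int_k\beta au^{2l}\ne0$. The right-hand side is then analytic in $t$ and not identically zero, whereas it vanishes for $f_T$. ∎

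## V. Limiting regimes

At zero temperature $f=0$, and the stress (23) reduces to the isotropic pressure $n_0\mathcal E'-\mathcal E$. For $w=ge^{-l^2k^2}$ and $l\to0$,

$$\mathcal E(n)+\frac{n^2}2\int_k\frac{w^2}{k^2}\longrightarrow\frac{8}{15\pi^2}(gn)^{5/2}.$$

This is the familiar Lee–Huang–Yang energy [7]. The added term removes the second Born correction to $g$.

The tensor equations in this limit differ from those of Refs. [1, 2] in two ways.

First, the pressure equation contains the interaction. For isotropic $w$, Eq. (26) gives $P_2^{\alpha\beta}=P(n_0)\delta^{\alpha\beta}$ with $P>0$, and $P_3=0$. The right-hand side of (28) for $r=2$ then equals

$$P\,(\partial_\alpha v_0^\beta+\partial_\beta v_0^\alpha)+(P-n_0P')\,\delta^{\alpha\beta}\,\nabla\cdot v_0.$$

It is nonzero wherever the flow has shear, and it has the same order as the terms on the left.

Second, the quantum fluctuations generate no pressure flux at this order: Theorem 1 gives $Q_3=O(\eta\bar\varepsilon)$. In Ref. [1] the flux is driven by a second interaction constant $g_2$, introduced through the integral $\int x^\delta\partial_\alpha\partial_\beta\partial_\gamma U\,d^3x$. Integration by parts shows that this integral vanishes for every smooth, rapidly decreasing potential.

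The interaction-free pressure equation of the normal fluid in Ref. [1] is recovered formally for particle-like excitations. Setting $\lambda=1$ and $w=g$ in (27) gives $I=g\nabla n_0\cdot\nabla_kf$. This acceleration raises the force on a thermal atom from $-g\nabla n_0$ to $-2g\nabla n_0$. It does not depend on $k$, so it drops out of the moments taken about the mean velocity of the cloud.

## VI. Conclusion

The collisionless two-fluid model with quantum fluctuations has been derived from the many-particle Schrödinger equation, with no factorization or closure assumed at positive times. It gives the first correction to the mean-field density and current, and the leading term of every higher tensor, with error $O(\eta\,\varepsilon\ln(1/\varepsilon))$. The interaction terms have been found at every rank. At nonzero temperature no finite set of these tensors can replace the kinetic equation.

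The result concerns Gaussian initial states and smooth flows without vacuum or vortices, and it treats the back-reaction to first order in $\eta$. The exponent $\kappa$ given by the proof is large and has not been optimized. Since the microscopic collision rate is expected to be of order $\eta$, the equations should hold whenever $\eta\ll\varepsilon$. That wider range is not proved here.
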